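# Rounding fractional covers with almost no loss in density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Talagrand conjectured that the expectation threshold $q$ and the fractional expectation threshold $q_f$ agree up to a universal factor $L$. After bounds of Pham, Park, and Fang and Wang, OpenAI proved this with $L=25\cdot512^4$. That theorem rounds a fractional cover at a price of $L^t$ for each set of size $t$. We reduce the price to $e^{o(t)}$. Consequently, for every $\delta>0$, the integral covering cost at density $(1-\delta)p$ is at most $C(\delta)$ times the fractional cost at density $p$. This is false for $\delta=0$. We deduce that three unions suffice in Talagrand's discrete convexity problem, with no loss in density. We also show that $q_f\le168\,q$.

## 1. Introduction

Let $V$ be a finite set and let $p=(p_x)_{x\in V}$ be a vector of positive reals. Put $p^S=\prod_{x\in S}p_x$. A number $p$ is identified with a constant vector, and logarithms are natural. For a *weighting* $\lambda:2^V\to[0,\infty)$, write
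$$\lambda[H]=\sum_{S\subseteq H}\lambda_S,\qquad \|\lambda\|=\sum_S\lambda_Sp^S .$$

Let $\mathcal F\subseteq2^V$. We call $\lambda$ a *fractional cover* of $\mathcal F$ if $\lambda[H]\ge1$ for all $H\in\mathcal F$. Its *cost* at $p$ is $\|\lambda\|$. A family $\mathcal G$ is a *cover* of $\mathcal F$ if each $H\in\mathcal F$ contains a member of $\mathcal G$. Its cost is $\sum_{G\in\mathcal G}p^G$.

Let $c_p(\mathcal F)$ and $c_p^*(\mathcal F)$ be the least costs of a cover and of a fractional cover. The family is *$p$-small* if $c_p(\mathcal F)\le1/2$. For a nontrivial increasing family, $q(\mathcal F)$ and $q_f(\mathcal F)$ are the largest numbers $p$ with $c_p(\mathcal F)\le1/2$ and $c^*_p(\mathcal F)\le1/2$, respectively. Clearly $q\le q_f$.

### Previous results

Talagrand [10, Conjecture 6.3] conjectured that $q_f\le Lq$ for a universal $L$. The general upper bounds on $q_f/q$ are:

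- $O(\log\log|V|)$, by Pham [9] together with Fischer and Person [3];
- $O(\max\{1,\log\log(1/q)\})$, by Park [8];
- $64\log_2^*(|V|+2)$, by Fang and Wang [2];
- $25\cdot512^4$, by OpenAI [6], which proves the conjecture.

The last result is the strongest we know of. It says that $c_p(\mathcal F)\le1/2$ whenever some fractional cover satisfies $\sum_S\lambda_Sp^{|S|}L^{|S|}\le1/2$, where $L=25\cdot512^4$.

### New results

We replace the exponential factor $L^{|S|}$ by a subexponential one. For $t\ge0$ put
$$\psi(t)=\frac{\log\log(t+16)}{\log(t+16)} .$$
This function is positive and decreases to $0$.

**Theorem 1.** There is an absolute constant $B$ such that, for all $V$, $p$, $\mathcal F$ and every fractional cover $\lambda$ of $\mathcal F$,
$$c_p(\mathcal F)\le\sum_S\lambda_S\,p^S\,e^{B|S|\psi(|S|)} .$$

Since $\psi$ is bounded, Theorem 1 implies Talagrand's conjecture. Since $\psi\to0$, it also shows that the density constant is asymptotically $1$.

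**Corollary 2.**

(a) For each $\delta\in(0,1)$ there is $C(\delta)<\infty$ such that, for all $V$, $p$ and $\mathcal F$,
$$c_{(1-\delta)p}(\mathcal F)\le C(\delta)\,c_p^*(\mathcal F).$$
In particular, if $c^*_p(\mathcal F)\le 1/(2C(\delta))$, then $\mathcal F$ is $(1-\delta)p$-small.

(b) If some fractional cover witnessing $q_f(\mathcal F)$ is supported on sets of size at least $t$, then
$$q_f(\mathcal F)\le e^{B\psi(t)}q(\mathcal F)=\bigl(1+o_{t\to\infty}(1)\bigr)\,q(\mathcal F).$$

One cannot take $\delta=0$ in (a).

**Proposition 3.** For every large $t$ there are $\mathcal F$, $p\in(0,1)$ and a fractional cover $\lambda$ supported on $t$-sets such that $c_p(\mathcal F)\ge\frac{t}{30\log t}\|\lambda\|$.

Park's motivation in [8] was Talagrand's discrete convexity problem. Let $\mu_p$ be the Bernoulli product measure on $2^V$. For $\mathcal A\subseteq 2^V$, let $\mathcal A^{(k)}$ be the family of sets not contained in any union of $k$ members of $\mathcal A$. The following were known when $\mu_p(\mathcal A)$ exceeds a suitable absolute constant less than $1$:

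- $\mathcal A^{(3)}$ is $p^{C}$-small for an absolute $C$ (Hua, Song and Tudose [4]);
- $\mathcal A^{(2)}$ is $p/(50\cdot512^4)$-small (OpenAI [6], using Li [5]);
- $\mathcal A^{(k)}$ is $p$-small for $k=2^{75}$ (OpenAI [7]).

**Theorem 4.** For $k\in\{2,3\}$, $p,\delta\in(0,1)$ and every $\mathcal A\subseteq2^V$,
$$c_{(1-\delta)kp/2}\bigl(\mathcal A^{(k)}\bigr)\le4C(\delta)\bigl(1-\mu_p(\mathcal A)\bigr).$$
In particular, there is an absolute $\varepsilon_0>0$ such that $\mathcal A^{(3)}$ is $p$-small whenever $\mu_p(\mathcal A)\ge1-\varepsilon_0$.

We do not compute $B$. To improve the worst-case numerical constant as well, we give a separate and more economical version of the argument of [6]. We do not claim that its constant is optimal.

**Theorem 5.** Every nontrivial increasing family satisfies $q_f\le168\,q$.

### Method

The proof of Theorem 1 is self-contained and does not use selector processes. We take the $m$-th power of a fractional cover by $t$-sets, which puts weight on the unions $S_1\cup\dots\cup S_m$. Either this power covers $H$ cheaply, or $H$ contains a small "core". The cores can be covered integrally by random sampling.

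The loss in this dichotomy is governed by the information needed to describe $S_i\cap(S_1\cup\dots\cup S_{i-1})$ as a subset of $S_i$. The trivial bound is $t$ bits. The main step, Lemma 8, shows that $o(t)$ bits suffice.

Several ingredients have antecedents. Random sampling of fractional covers is used in [3], and Lemma 6 is close in spirit to the covering lemma of [7]. Products of fractional covers appear in [2]. The choice of the set $P$ in Lemma 8 is a variant of the maximal-link argument for sunflowers [1], and of the "pinning" technique from information theory.

### Conventions for Sections 2–5

Fix $V$ and $p$, and write $c=c_p$ and $c^*=c_p^*$. Put
$$h(t)=Bt\psi(t),\qquad\|\lambda\|_h=\sum_S\lambda_Sp^Se^{h(|S|)} .$$
Let $c_h^*(\mathcal F)$ be the least value of $\|\lambda\|_h$ over fractional covers of $\mathcal F$. Theorem 1 says that $c\le c_h^*$.

Both $c$ and $c_h^*$ are monotone and subadditive in $\mathcal F$. Also $c\le1$, because $\{\emptyset\}$ is a cover. The function $h$ is increasing. Since $\psi$ is decreasing,
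$$h(t+u)\le h(t)+B\psi(t)\,u\qquad(t,u\ge0).\tag{1}$$

## 2. Families of bounded sets

**Lemma 6.** If every member of $\mathcal F$ has size at most an integer $k\ge1$, then $c(\mathcal F)\le4k^2c^*(\mathcal F)$.

*Proof.* Let $\lambda$ be a fractional cover of least cost. Every $T\subseteq V$ satisfies $\sum_{S\supseteq T}\lambda_Sp^{S\setminus T}\le1$. Otherwise, replacing all the weight on supersets of $T$ by weight $1$ on $T$ would give a cheaper fractional cover. Grouping the sets $S$ according to $T=S\cap Y$, we get
$$\sum_S\lambda_Sp^{S\setminus Y}\le2^k\qquad\text{whenever }|Y|\le k.\tag{2}$$

Let $\mathcal S=\{S:\lambda_S\ge2^{-k-1}\}$. For $H\in\mathcal F$, let $H^\circ$ be the union of the members of $\mathcal S$ contained in $H$. As $H$ has at most $2^k$ subsets, $\lambda[H^\circ]\ge1/2$. Moreover, $H^\circ$ is a union of $k$ members of $\mathcal S$, with repetitions allowed.

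Put $\mathcal K=\{H^\circ:H\in\mathcal F\}$. Applying (2) $k-1$ times gives
$$\sum_{K\in\mathcal K}p^K\le2^{k(k+1)}\sum_{\substack{S_1,\dots,S_k\\|S_1\cup\dots\cup S_k|\le k}}\lambda_{S_1}\cdots\lambda_{S_k}\,p^{S_1\cup\dots\cup S_k}\le2^{2k^2}\|\lambda\| .$$

Select each $S$ independently with probability $1-e^{-3k^2\lambda_S}$. Then add every $K\in\mathcal K$ that contains no selected set. The result is a cover of $\mathcal F$. Each $K$ is added with probability at most $e^{-3k^2/2}\le2^{-2k^2}$. The expected cost is therefore at most $(3k^2+1)\|\lambda\|$. ∎

## 3. Powers of a fractional cover

Fix an absolute constant $m_*\ge2$ such that $\psi(m)\le\psi(t)/8$ whenever $t\ge1$ and $m\ge m_*e^{\sqrt t}$. It exists because $\psi\to0$ and $\psi(e^{\sqrt t})/\psi(t)\to0$. It does not depend on $B$.

Given an integer $t\ge1$, call an integer $m$ *admissible* if
$$m_*e^{\sqrt t}\le m\le M,\qquad\text{where } M=M(t)=\bigl\lceil m_*\exp(t^{5/6})\bigr\rceil .$$
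Note that $M$ is admissible. Every admissible $m$ satisfies
$$h(mt)\le m\,h(t)/8.\tag{3}$$

In this section and the next, $\lambda$ is a weighting supported on $t$-sets. Sets of positive weight are called *edges*. A *code* is a collection of numbers $\omega(S,T)\ge0$, indexed by edges $S$ and subsets $T\subseteq S$, such that $\sum_{T\subseteq S}\omega(S,T)\le1$ for each $S$.

For a sequence of edges $S_1,\dots,S_m$, write $Y_0=\emptyset$ and $Y_i=S_1\cup\dots\cup S_i$. Call $H\subseteq V$ *compressible* if, for some admissible $m$,
$$\Sigma_m(H):=\sum_{S_1,\dots,S_m\subseteq H}\ \prod_{i=1}^m\lambda_{S_i}\,\omega(S_i,S_i\cap Y_{i-1})\ \ge\ e^{-mh(t)/8}.$$

**Lemma 7.** For any code, the compressible sets can be split into two families $\mathcal F'$ and $\mathcal F''$ with
$$c(\mathcal F')\le4M^2t^2e^{h(t)/2}\|\lambda\|,\qquad c_h^*(\mathcal F'')\le M\|\lambda\| .$$

*Proof.* Put $\kappa=e^{-h(t)/2}$ and
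$$\tilde\lambda_T=\sum_{S\supseteq T}\lambda_S\,\omega(S,T)\,p^{S\setminus T}.$$
Since $\omega$ is a code, $\|\tilde\lambda\|\le\|\lambda\|$. Call $Y$ a *core* if $|Y|\le Mt$ and $\tilde\lambda[Y]\ge\kappa$. Let $\mathcal F'$ consist of the compressible sets that contain a core, and let $\mathcal F''$ consist of the other compressible sets.

The weighting $\tilde\lambda/\kappa$ is a fractional cover of the family of cores. Lemma 6 therefore gives the bound on $c(\mathcal F')$.

If $|Y|\le Mt$ and $Y$ is not a core, then
$$\sum_S\lambda_S\,\omega(S,S\cap Y)\,p^{S\setminus Y}\le\tilde\lambda[Y]<\kappa.\tag{4}$$

For admissible $m$, define a weighting $\xi^{(m)}$ as follows. Each sequence of edges $S_1,\dots,S_m$ for which none of $Y_1,\dots,Y_{m-1}$ is a core contributes
$$e^{mh(t)/8}\prod_{i=1}^m\lambda_{S_i}\,\omega(S_i,S_i\cap Y_{i-1})$$
to the weight of $Y_m$. If $H$ contains no core, then $\xi^{(m)}[H]=e^{mh(t)/8}\Sigma_m(H)$. Hence $\sum_m\xi^{(m)}$ is a fractional cover of $\mathcal F''$.

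To bound its cost, write $p^{Y_m}=\prod_ip^{S_i\setminus Y_{i-1}}$. Sum over $S_m,S_{m-1},\dots,S_2$ in turn using (4), and then over $S_1$. Since $|Y_m|\le mt$, we obtain
$$\|\xi^{(m)}\|_h\le e^{h(mt)}\,e^{mh(t)/8}\,\kappa^{m-1}\|\lambda\|\le\|\lambda\| .$$
The last inequality uses (3) and $m-1\ge m/2$. There are at most $M$ admissible values of $m$, so the lemma follows. ∎

## 4. A short code for the overlaps

**Lemma 8.** Let $B$ be a sufficiently large absolute constant. For every $t\ge1$ and every $\lambda$ supported on $t$-sets, there are a code $\omega$ and a family $\mathcal E$ such that:

- $c_h^*(\mathcal E)\le\|\lambda\|_h/(8t^2)$;
- every $H\notin\mathcal E$ with $\lambda[H]\ge1$ is compressible.

*Proof.* If $B\psi(t)\ge6$, take $\omega\equiv2^{-t}$ and $\mathcal E=\emptyset$. Then $\lambda[H]\ge1$ gives $\Sigma_m(H)\ge2^{-tm}\ge e^{-mh(t)/8}$.

Assume from now on that $B\psi(t)<6$. By choosing $B$ large, we may assume that $t$ exceeds any given absolute constant. All lower bounds on $t$ needed below are independent of $B$. Put
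$$\ell=\log t,\qquad\eta=t^{-2},\qquad\varepsilon=\ell^{-2},\qquad D=\exp(t^{2/3}),\qquad J=\Bigl\lfloor\frac{\ell}{20\log\ell}\Bigr\rfloor .$$
Define scales $K_0=D$ and $K_{j+1}=K_j^{\ell^3}$. Then $\log K_J\le t^{2/3+3/20}=t^{49/60}$, so $\lceil K_j^4\rceil$ is admissible for $0\le j\le J$.

Call a set *short* if it has at most $\sqrt t$ elements. An edge has at most $(t+1)^{\sqrt t}\le\sqrt D$ short subsets.

**Step 1: a smoothed weighting.** For $U\subseteq V$ and $P\subseteq X\subseteq V$, define
$$\beta_U=\eta^{|U|}\sum_{S\supseteq U}\lambda_Sp^{S\setminus U},\qquad\Phi(P,X)=\sum_{P\subseteq U\subseteq X}\beta_U .$$
The function $\Phi$ is increasing in $X$. For an edge $S$ we have $\beta_S=\eta^t\lambda_S$, so $\Phi(P,S)>0$ for all $P\subseteq S$. Since $\beta$ is supported on sets of size at most $t$,
$$\sum_{x\in X}\Phi(P\cup\{x\},X)\le t\,\Phi(P,X).\tag{5}$$

We claim that, for every edge $S$ and every $P\subseteq S$,
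$$\sum_{U\supseteq P}\beta_U\,p^{U\setminus S}e^{6|U\setminus S|}\le2\,\Phi(P,S).\tag{6}$$
Indeed, the terms with a given intersection $U\cap S=U_0$ sum to
$$\eta^{|U_0|}\sum_{S'\supseteq U_0}\lambda_{S'}\,p^{S'\setminus U_0}\sum_{U_1\subseteq S'\setminus S}(e^6\eta)^{|U_1|}\le(1+e^6\eta)^t\beta_{U_0}\le2\beta_{U_0}.$$
Summing over $P\subseteq U_0\subseteq S$ proves (6).

**Step 2: the exceptional family.** Call an edge $S\subseteq H$ *good for $H$* if
$$\Phi(P,H)\le D\,\Phi(P,S)\qquad\text{for every short }P\subseteq S,$$
and *bad* otherwise. Let $\mathcal E_1$ be the family of sets $H$ whose bad edges have total $\lambda$-weight at least $1/2$. Let $\mathcal E_2=\{H:\Phi(\emptyset,H)\ge D\}$, and put $\mathcal E=\mathcal E_1\cup\mathcal E_2$.

For each edge $S$, each short $P\subseteq S$ and each $U\supseteq P$, add the weight
$$\frac{2\lambda_S\,\beta_U}{D\,\Phi(P,S)}$$
to the set $S\cup U$. If $S$ is bad for $H$, the triples $(S,P,U)$ put total weight at least $2\lambda_S$ on subsets of $H$. So this weighting is a fractional cover of $\mathcal E_1$.

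By (1), $h(|S\cup U|)\le h(t)+6|U\setminus S|$. Hence (6) gives
$$c_h^*(\mathcal E_1)\le\sum_S\lambda_Sp^Se^{h(t)}\cdot\sqrt D\cdot\frac4D=\frac{4\|\lambda\|_h}{\sqrt D}.$$

Next, $\beta/D$ is a fractional cover of $\mathcal E_2$, and $\|\beta\|_h\le(1+\eta)^t\|\lambda\|_h\le2\|\lambda\|_h$. Altogether,
$$c_h^*(\mathcal E)\le6D^{-1/2}\|\lambda\|_h\le\|\lambda\|_h/(8t^2).$$

**Step 3: the code.** For an edge $S$, a short $P\subseteq S$ and $x\in S$, put
$$g_{S,P}(x)=\frac{\Phi(P\cup\{x\},S)}{\Phi(P,S)} .$$
Given also $0\le j<J$, define
$$S^-=\{x\in S:g_{S,P}(x)\ge K_j^{-2}\},\qquad S^+=\{x\in S:g_{S,P}(x)>D/K_{j+1}\}.$$
These sets depend only on $(S,P,j)$, and $S^-\subseteq S^+$. The code predicts that the overlap lies between them. For $T\subseteq S$, let
$$\omega_{P,j}(S,T)=2^{-|S^+\setminus S^-|}\;t^{-|S^-\setminus T|-|T\setminus S^+|}.$$
Then $\sum_{T\subseteq S}\omega_{P,j}(S,T)\le(1+1/t)^t\le e$. Since $eJ\sqrt D\le D$, the formula
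$$\omega(S,T)=\frac1D\sum_{\text{short }P\subseteq S}\ \sum_{j=0}^{J-1}\omega_{P,j}(S,T)$$
defines a code.

For the rest of the proof, fix $H\notin\mathcal E$ with $\lambda[H]\ge1$. We show that $H$ is compressible.

**Step 4: choosing $P$.** For $P\subseteq H$, let $a(P)$ be the total $\lambda$-weight of the good edges $S$ with $P\subseteq S\subseteq H$. We have
$$a(\emptyset)\ge\tfrac12,\qquad\Phi(\emptyset,H)<D,\qquad\Phi(P,H)\ge\eta^ta(P).$$
Among the sets with $a(P)>0$, fix one that maximizes
$$a(P)\,\Phi(P,H)^{-\varepsilon}D^{-|P|}.$$

Put $\rho=a(P)/a(\emptyset)\in(0,1]$. Then
$$\frac{\Phi(P,H)}{\Phi(\emptyset,H)}\ge\frac{\eta^t\rho}{2D}\ge t^{-3t}\rho .$$
Comparing $P$ with $\emptyset$ in the maximization gives $\rho\ge(t^{-3t}\rho)^\varepsilon D^{|P|}$. That is,
$$\rho^{1-\varepsilon}\ge e^{-3t/\ell}D^{|P|}.$$
It follows that
$$|P|\le3t^{1/3}/\ell\le\sqrt t-1,\qquad a(P)\ge\rho/2\ge e^{-5t/\ell}.\tag{7}$$

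Let $\pi$ be the probability distribution giving mass $\lambda_S/a(P)$ to each good edge $S$ with $P\subseteq S\subseteq H$. For $x\in H$, write
$$\pi(x)=\Pr_{S\sim\pi}(x\in S)=\frac{a(P\cup\{x\})}{a(P)},\qquad\gamma(x)=\frac{\Phi(P\cup\{x\},H)}{\Phi(P,H)} .$$
Then $\sum_x\pi(x)=t$, and (5) gives $\sum_x\gamma(x)\le t$. Comparing $P$ with $P\cup\{x\}$ in the maximization gives
$$\pi(x)\le D\,\gamma(x)^{\varepsilon}.\tag{8}$$
This also holds, trivially, when $x\in P$ or $\pi(x)=0$.

Let $S$ be in the support of $\pi$ and let $x\in S$. By (7), both $P$ and $P\cup\{x\}$ are short. Since $S$ is good and $\Phi$ is increasing in its second argument,
$$\gamma(x)/D\le g_{S,P}(x)\le D\,\gamma(x).\tag{9}$$

**Step 5: choosing the scale.** The $J$ sets
$$W_j=\{x\in H:1/K_{j+1}<\gamma(x)\le1/K_j\},\qquad0\le j<J,$$
are disjoint. Fix $j$ with $\sum_{x\in W_j}\pi(x)\le t/J$. Put $K=K_j\ge D$ and $m=\lceil K^4\rceil$, and form $S^\pm$ using this $P$ and $j$.

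For $S$ in the support of $\pi$, (8) and (9) give the following.

- (i) If $x\in S^-$, then $\gamma(x)\ge K^{-2}/D\ge K^{-3}$.
- (ii) If $x\in S^+\setminus S^-$, then $1/K_{j+1}<\gamma(x)<DK^{-2}\le1/K$. So $x\in W_j$.
- (iii) If $x\in S\setminus S^+$, then $\gamma(x)\le D^2K^{-\ell^3}$. So $\pi(x)\le D^{1+2\varepsilon}K^{-\ell}\le K^{-6}$.

Sample $S_1,\dots,S_m$ independently from $\pi$, and put $T_i=S_i\cap Y_{i-1}$.

The sets $S_i^-\setminus T_i=S_i^-\setminus Y_{i-1}$ are pairwise disjoint. By (i) they lie in $\{x\in H:\gamma(x)\ge K^{-3}\}$, which has at most $tK^3$ elements. Hence
$$\sum_{i=1}^m|S_i^-\setminus T_i|\le tK^3\le m.$$
By (ii) and the choice of $j$,
$$\mathbb E\,|S_i^+\setminus S_i^-|\le t/J.$$
By (iii) and the independence of $S_i$ and $Y_{i-1}$,
$$\mathbb E\,|T_i\setminus S_i^+|\le tmK^{-6}\le1.$$

Since $\omega\ge\omega_{P,j}/D$, these three bounds give
$$\mathbb E\sum_{i=1}^m\log\frac1{\omega(S_i,T_i)}\le m\bigl(t^{2/3}+t/J+2\ell\bigr).$$
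By Jensen's inequality and (7),
$$\Sigma_m(H)\ge a(P)^m\,\mathbb E\prod_{i=1}^m\omega(S_i,T_i)\ge\exp\Bigl(-m\bigl(5t/\ell+t^{2/3}+t/J+2\ell\bigr)\Bigr).$$
The inner bracket equals $(20+o(1))\,t\psi(t)$, so it is at most $25\,t\psi(t)$ for large $t$. If $B\ge200$, this is at most $h(t)/8$. Thus $H$ is compressible. ∎

## 5. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Choose $B$ so large that Lemma 8 holds and that
$$e^{h(t)/2}\ge16\,M(t)^2t^4\qquad\text{for all }t\ge1.$$
This is possible because $\log M(t)=O(t^{5/6})$, independently of $B$.

Suppose $\lambda$ is supported on $t$-sets, so that $\|\lambda\|=e^{-h(t)}\|\lambda\|_h$. Apply Lemma 7 to the code from Lemma 8, and add $\mathcal E$ to $\mathcal F''$. We obtain families with
$$\{H:\lambda[H]\ge1\}\subseteq\mathcal F'\cup\mathcal F'',\qquad c(\mathcal F')\le\frac{\|\lambda\|_h}{4t^2},\qquad c_h^*(\mathcal F'')\le\frac{\|\lambda\|_h}{4t^2}.\tag{10}$$

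Let $\Lambda$ be the maximum of $c(\mathcal F)/c_h^*(\mathcal F)$ over the finitely many nonempty families $\mathcal F\subseteq2^V$. The denominators are positive, so $\Lambda$ is finite. Suppose that $\Lambda>1$. Let $\mathcal F$ attain the maximum, and let $\lambda$ be a fractional cover with $\|\lambda\|_h=c_h^*(\mathcal F)$.

We have $\|\lambda\|_h<c(\mathcal F)\le1$. We may therefore assume $\lambda_\emptyset=0$: deleting this weight and dividing the others by $1-\lambda_\emptyset$ gives a fractional cover without increasing $\|\lambda\|_h$.

For $t\ge1$, let $\lambda^{(t)}$ be $2t^2$ times the restriction of $\lambda$ to $t$-sets. Since $\sum_t1/(2t^2)<1$, each $H\in\mathcal F$ satisfies $\lambda^{(t)}[H]\ge1$ for some $t$. Apply (10) to every $\lambda^{(t)}$ and take unions over $t$. This gives $\mathcal F\subseteq\mathcal F'\cup\mathcal F''$ with
$$c(\mathcal F')\le\tfrac12\|\lambda\|_h,\qquad c_h^*(\mathcal F'')\le\tfrac12\|\lambda\|_h .$$
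By the definition of $\Lambda$,
$$\Lambda\|\lambda\|_h=c(\mathcal F)\le c(\mathcal F')+\Lambda\,c_h^*(\mathcal F'')\le\frac{1+\Lambda}2\,\|\lambda\|_h .$$
This contradicts $\Lambda>1$. ∎

*Proof of Corollary 2.* For (a), apply Theorem 1 at density $(1-\delta)p$, and take
$$C(\delta)=\sup_{t\ge0}\,(1-\delta)^te^{h(t)}.$$
This is finite because $h(t)=o(t)$.

For (b), put $p=e^{-B\psi(t)}q_f$. If $|S|\ge t$, then $p^{|S|}e^{h(|S|)}\le q_f^{|S|}$. So Theorem 1 gives $c_p(\mathcal F)\le1/2$. ∎

## 6. Proof of Proposition 3

We use the classical deletion argument for Turán problems. Put
$$s=\lfloor t/(4\log t)\rfloor,\qquad y=st,\qquad k=y+t,\qquad\varphi(u)=\prod_{i=1}^u(1+i/y)^{-1}.$$
Then
$$\varphi(t)\le e^{-t^2/(4y)}\le1/t,\qquad\varphi(t+s)\ge e^{-s(t+s)/y}\varphi(t)\ge e^{-2}\varphi(t).$$

Let $\mathcal F$ consist of the subsets of $[n]$ of size at least $k$. Put $p=y/n$, and let $n\to\infty$ with $t$ fixed. Giving each $t$-set the weight $1/\binom kt$ defines a fractional cover $\lambda$ with $\|\lambda\|\to\varphi(t)$.

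Let $\mathcal G$ be a cover. If $\emptyset\in\mathcal G$, its cost is at least $1\ge t\varphi(t)$.

Otherwise every $(k+s)$-set contains at least $s+1$ members of $\mathcal G$. If one contained fewer, deleting a point from each of them would leave an uncovered member of $\mathcal F$. Averaging over $(k+s)$-sets gives
$$\sum_{G\in\mathcal G}\binom{k+s}{|G|}\Big/\binom n{|G|}\ge s+1.$$
For each $j\le k+s$,
$$p^j\binom nj\Big/\binom{k+s}j\longrightarrow\prod_{i=0}^{j-1}\frac y{k+s-i}\ge\varphi(t+s).$$
So the cost of $\mathcal G$ is at least $(1-o(1))(s+1)e^{-2}\varphi(t)$, uniformly in $\mathcal G$. Since $4e^2<30$, the proposition follows for large $n$. ∎

## 7. Proof of Theorem 4

The fractional cover for $k=2$ is Li's argument [5] in primal form. For $k=3$ we average his kernel over the three pairs, which gains a factor $3/2$ in density.

Put $\alpha=\mu_p(\mathcal A)$. Since the least cost of a cover is at most $1$ and $C(\delta)\ge1$, we may assume $\alpha\ge1/2$. Let $r=p/(1-p)$. Define $\chi_x(A)=1$ if $x\notin A$ and $\chi_x(A)=-1/r$ if $x\in A$. Under $\mu_p$ these variables are independent, with mean $0$ and variance $1/r$. Put
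$$b_U=\mathbb E_{\mu_p}\Bigl[\mathbf 1_{\mathcal A}\prod_{x\in U}\chi_x\Bigr].$$
Then $b_\emptyset=\alpha$, and Parseval's identity gives $\sum_Ub_U^2r^{|U|}=\alpha$.

**Two sets.** If $H\in\mathcal A^{(2)}$ and $A_1,A_2\in\mathcal A$, some $x\in H$ lies in neither set. Therefore
$$\prod_{x\in H}\bigl(1-\chi_x(A_1)\chi_x(A_2)\bigr)=0.$$
Integrating over $\mathcal A^2$ with respect to $\mu_p^{\otimes2}$ gives $\sum_{U\subseteq H}(-1)^{|U|}b_U^2=0$. Hence the weights $b_U^2/\alpha^2$, for $U\ne\emptyset$, form a fractional cover of $\mathcal A^{(2)}$. Its cost at $r$ is $\alpha^{-1}-1$.

**Three sets.** If $H\in\mathcal A^{(3)}$ and $A_1,A_2,A_3\in\mathcal A$, then in the same way
$$\prod_{x\in H}\Bigl(1-\frac13\sum_{1\le i<j\le3}\chi_x(A_i)\chi_x(A_j)\Bigr)=0.$$
Expanding and integrating over $\mathcal A^3$ gives
$$\sum_{U\subseteq H}(-1/3)^{|U|}\sum_{I\sqcup J\sqcup K=U}b_{I\cup J}\,b_{J\cup K}\,b_{K\cup I}=0.$$
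The term $U=\emptyset$ equals $\alpha^3$. So a fractional cover of $\mathcal A^{(3)}$ is given by
$$\lambda_U=\alpha^{-3}\,3^{-|U|}\sum_{I\sqcup J\sqcup K=U}|b_{I\cup J}\,b_{J\cup K}\,b_{K\cup I}|\qquad(U\ne\emptyset).$$

Define a symmetric matrix $N$ by $N_{IJ}=|b_{I\cup J}|(r/2)^{|I\cup J|/2}$ for disjoint $I,J\subseteq V$, and $N_{IJ}=0$ otherwise. The cost of $\lambda$ at $3r/2$ is exactly $\alpha^{-3}\operatorname{tr}N^3-1$. Moreover,
$$\operatorname{tr}N^2=\sum_U2^{|U|}b_U^2(r/2)^{|U|}=\alpha,\qquad\operatorname{tr}N^3\le(\operatorname{tr}N^2)^{3/2}=\alpha^{3/2}.$$
Thus the cost is at most $\alpha^{-3/2}-1$.

Since $p\le r$, in both cases
$$c^*_{kp/2}\bigl(\mathcal A^{(k)}\bigr)\le\alpha^{-3/2}-1\le4(1-\alpha),$$
where the last inequality follows from convexity on $[1/2,1]$. Now apply Corollary 2(a). For the final assertion, take $k=3$, $\delta=1/3$ and $\varepsilon_0=1/(8C(1/3))$. ∎

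## 8. Proof of Theorem 5

This section is independent of the others. The scheme is the multiscale selector argument of [6], which builds on [9] and on earlier work of Park and Pham and of Bednorz, Martynek and Meller. Our changes are the use of Jensen's inequality in the rounding step, an exact multinomial summation, and the choice of parameters.

Let $p=q_f(\mathcal F)/168$, and let $\lambda$ be a fractional cover of cost at most $1/2$ at $168p$. Suppose that $\mathcal F$ is not $p$-small. For $H\in\mathcal F$ and $x\in V$, put
$$w_H(x)=\frac1{\lambda[H]}\sum_{S:\,x\in S\subseteq H}\lambda_S\in[0,1].$$

Let $s$ be the largest integer with $\sum_{i=1}^{s}42\cdot20^{i-1}p<1$. Choose $a:V\to\{1,\dots,s+1\}$ by colouring the points independently. Colour $i\le s$ has probability $\pi_i=42\cdot20^{i-1}p$. Colour $s+1$ has the remaining probability $\pi_{s+1}\le42\cdot20^sp$.

Put $d_i=5^{-i}$. Call $a$ *successful* if some $H\in\mathcal F$ satisfies
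$$\sum_xw_H(x)\bigl(d_i-\mathbf 1[a(x)>i]\bigr)\ge0\qquad\text{for all }1\le i\le s.$$
We show that success has probability at most $1/2$ and failure has probability less than $1/2$, a contradiction.

**Success.** Let $Z_x=3\cdot80^{1-a(x)}$. Then $\mathbb EZ_x\le126p\sum_{i\ge0}4^{-i}=168p$.

If $H$ witnesses success, summing its inequalities over $i$ gives $\sum_xw_H(x)(a(x)-1)\le\frac14\sum_xw_H(x)$. Since $80<3^4$, this implies $\sum_xw_H(x)\log Z_x\ge0$. By Jensen's inequality,
$$\sum_S\lambda_S\prod_{x\in S}Z_x\ge\lambda[H]\exp\Bigl(\sum_xw_H(x)\log Z_x\Bigr)\ge1.$$
The left side has mean at most $1/2$. So $\Pr(\text{success})\le1/2$.

**Failure.** For colourings $z\le a$, put
$$U(a,z)=\{x:z(x)<a(x)\},\qquad m_i=|\{x:z(x)\le i<a(x)\}|.$$
Call $(a,z)$ *feasible* if there are $H\in\mathcal F$ and $u_1,\dots,u_s\in[0,1]$ such that, for each $i\le s$,
$$\begin{gathered}R_i:=\{x:w_H(x)>u_i\}\subseteq\{x:z(x)\le i\},\\ \sum_x\min\{w_H(x),u_i\}\bigl(d_i-\mathbf 1[z(x)>i]\bigr)\ge m_iu_i.\end{gathered}\tag{11}$$
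If $(a,a)$ is feasible, then $a$ is successful, because removing the truncation adds only nonnegative terms.

For each $a$ and each $H_0\in\mathcal F$, choose a feasible pair $(a,z)$ with $U(a,z)\subseteq H_0$ that maximizes $\sum_xz(x)$. Such a pair exists: recolour $H_0$ with colour $1$, and take $H=H_0$ and all $u_i=0$.

For fixed $a$, the chosen sets $U(a,z)$ cover $\mathcal F$, so their cost exceeds $1/2$. Hence
$$\tfrac12\Pr(\text{failure})\le\sum_{\text{chosen }(a,z),\ z\ne a}\Pr(a)\,p^{|U(a,z)|},\tag{12}$$
where each chosen pair is counted once.

Group these pairs according to $z$ and the numbers $n_{ij}=|\{x:z(x)=i,\ a(x)=j\}|$ for $i<j$. Put $t_i=\sum_{j>i}n_{ij}$ and $t=\sum_it_i=|U(a,z)|$. The group determines every $m_i$, so one witness $(H,u_1,\dots,u_s)$ serves the whole group. Fix such an $H$, and take each $u_i$ as large as possible. Two facts follow.

- We have $|R_i|\le m_i/d_i\le t/d_i$. Otherwise a small increase of $u_i$ would preserve (11), since the two sides of the inequality have right derivatives $d_i|R_i|$ and $m_i$.
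- Every $x$ with $z(x)=i<a(x)$ lies in $R_i$. Otherwise raise $z(x)$ to $i+1$. This affects only the $i$-th condition in (11). It preserves the inclusion, lowers the left side of the inequality by at most $u_i$, and lowers the right side by exactly $u_i$. The new pair is feasible, contradicting the maximality of $\sum_xz(x)$.

So the group contains at most
$$\prod_{i=1}^s\frac{(t/d_i)^{t_i}}{t_i!}\binom{t_i}{(n_{ij})_{j>i}}$$
pairs. Each of them satisfies
$$\Pr(a)\,p^t=\Pr(z)\prod_{i=1}^s\Bigl[(p/\pi_i)^{t_i}\prod_{j>i}\pi_j^{n_{ij}}\Bigr].$$

Sum over $z$, then over the $n_{ij}$ with given $t_i$, and then over the $t_i$ with given $t$. By the multinomial theorem and $\sum_{j>i}\pi_j\le1$, the right side of (12) is at most
$$\sum_{t\ge1}\frac{(t\sigma)^t}{t!},\qquad\text{where }\ \sigma=\sum_{i=1}^s\frac p{d_i\pi_i}\le\frac{10}{63}<0.16 .$$
Consecutive terms have ratio at most $e\sigma<0.44$. The series is therefore at most
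$$0.16+0.0512+\frac{0.0185}{0.56}<\frac14 .$$
Thus $\Pr(\text{failure})<1/2$, as required. ∎
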